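\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{que}[theorem]{Question}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\rest}{{\restriction}}

\begin{document}

\begin{center}
{\large CLUBS AND SQUARES ON $\omega_2$ WITHOUT CARDINAL ARITHMETIC}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract.} We determine in ZFC which subsets of $\omega_2$ can acquire a club in a generic extension that preserves $\omega_2$ and the stationary subsets of $\omega_1$. Apart from fatness, the only obstruction is a disjoint stationary sequence. Whenever a club can be added, it can be added by a forcing of size $\aleph_2$ which preserves all cofinalities and the continuum function, and which also adds a $\square_{\omega_1}$-sequence. In particular, $\square_{\omega_1}$ can be forced over every model of ZFC without collapsing any cardinal.
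\end{quote}

\emph{MSC}: 03E05; 03E35; 03E40

\emph{Keywords}: Fat stationary set; Disjoint stationary sequence; Square; Cardinal preservation

\section{Introduction}

Recall that every stationary subset of $\omega_1$ contains a club in some $\omega_1$-preserving generic extension \cite{BHK}. At $\omega_2$ stationarity is not enough. A set $S\subseteq\omega_2$ is \emph{fat} if for every club $C$, the set $S\cap C$ contains a closed set of order type $\omega_1+1$. Abraham and Shelah \cite{AS} showed that under CH one can add a club through any fat set without adding $\omega_1$-sequences of ordinals. Their forcing preserves all cardinals if in addition $2^{\aleph_1}=\aleph_2$. This leaves two problems when no cardinal arithmetic is assumed: (A) which sets can acquire a club, and (B) whether objects of size $\aleph_2$, such as clubs and square sequences, can be added without collapsing larger cardinals.

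Regarding (A), Friedman \cite{Fr} and Mitchell \cite{Mi} added clubs to $\omega_2$ with finite conditions. Friedman's construction replaces CH by the existence of a thin stationary family of countable sets. Friedman and Krueger \cite{FK} then showed that some hypothesis is needed: under Martin's Maximum there is a fat set which has no club subset in any extension preserving $\omega_1$ and $\omega_2$. Their obstruction is a disjoint club sequence, and Krueger \cite{Kr09} introduced the weaker notion of a disjoint stationary sequence. These results give sufficient conditions and obstructions, but no exact criterion. By work of Stanley \cite{St}, a first-order criterion cannot be expected if arbitrary outer models are allowed. In this paper we give an exact criterion for forcings which preserve $\omega_2$ and the stationary subsets of $\omega_1$ (Theorem \ref{main}). It follows that every fat set can acquire a club by such a forcing if and only if no stationary subset of $\omega_2$ carries a disjoint stationary sequence.

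Regarding (B), Jensen's forcing for $\square_{\omega_1}$ collapses $2^{\aleph_1}$ to $\aleph_2$. Dolinar and D\v zamonja \cite{DD}, Krueger \cite{Kr14} and Neeman \cite{Ne17} added $\square_{\omega_1}$ with finite conditions while preserving $\omega_1$ and $\omega_2$, but the size of their forcings depends on cardinal arithmetic. The closest result in ZFC is due to Asper\'o \cite{As}. In the course of collapsing $\aleph_3$ and no other cardinal, he adds a \emph{partial} square sequence on $\omega_2$ by a cardinal-preserving forcing. We obtain the full principle $\square_{\omega_1}$ in ZFC, with a forcing of size $\aleph_2$.

Our results concern $\omega_2$ only, and the criterion does not cover forcings which destroy stationary subsets of $\omega_1$.

\subsection{An outline of the argument}

The natural forcing $\PP$ which adds a club and a square sequence by initial segments is too large. We therefore use $\R=\PP\cap N$, where $N$ is an elementary submodel of size $\aleph_2$. This poset has no useful closure, so we have to prepare the universe to make it distributive. The whole forcing is
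\[
\Add(\omega,\omega_1)*\dot\A*\dot\R .
\]
The idea of using Cohen reals to recover the distributivity of a closed forcing taken from a small model is due to Abraham \cite{Ab}. It takes care of countably many dense sets. The forcing $\A$ does the same for $\aleph_1$ many dense sets: it adds generic clubs in stationarily many ordinals of cofinality $\omega_1$, and these clubs guide the construction of decreasing sequences in $\R$.

The conditions of $\A$ are countable. To preserve $\omega_2$, we require their restrictions to belong to prescribed models of size $\aleph_1$, in the spirit of the side conditions of \cite{Mi,Ne14}. The main difficulty is to find countable generic filters which respect all these requirements at once (Lemma \ref{good}). The induction used there is modelled on Shelah's proof that countable support iterations preserve properness.

The paper is structured as follows. In Section \ref{prelim} we analyse disjoint stationary sequences and collect some standard facts. In Section \ref{secmain} we prove the theorem. The final section lists open questions.

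\section{Preliminaries}\label{prelim}

We call a forcing \emph{stationary set preserving} if it preserves the stationary subsets of $\omega_1$. Let $S^2_1$ be the set of ordinals of cofinality $\omega_1$ in the interval $(\omega_1,\omega_2)$. For $S\subseteq\omega_2$ let
\[
S^*=\{\delta\in S\cap S^2_1 \mid S\cap\delta\text{ contains a club subset of }\delta\}.
\]
Thus $S$ is fat if and only if $S^*$ is stationary. A closed bounded set of ordinals is understood to contain its supremum.

\subsection{Disjoint stationary sequences}

\begin{definition}[\cite{Kr09}]
A set $A\subseteq S^2_1$ \emph{carries a disjoint stationary sequence} if there are pairwise disjoint sets $\mathcal S_\delta$, $\delta\in A$, such that each $\mathcal S_\delta$ is stationary in $[\delta]^{\le\omega}$. We do not require $A$ to be stationary.
\end{definition}

Fix a sequence $\vec f$ of bijections $f_\delta:\omega_1\to\delta$ for $\omega_1\le\delta<\omega_2$. A countable set is \emph{old at $\delta$} if it equals $f_\beta[j]$ for some $\beta<\delta$ and $j<\omega_1$. Let
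\[
R=\{\delta\in S^2_1\mid f_\delta[i]\text{ is old at $\delta$ for club many }i<\omega_1\}.
\]
The following lemma is a version of Krueger's connection between disjoint stationary sequences and internally club models \cite{Kr09}.

\begin{lemma}\label{dss}
For $A\subseteq S^2_1$, the set $A\cap R$ is nonstationary if and only if $A\cap C$ carries a disjoint stationary sequence for some club $C$.
\end{lemma}

\begin{proof}
For $\delta\in S^2_1\setminus R$, let $\mathcal S_\delta$ consist of those sets $f_\delta[i]$ which are not old at $\delta$. It is stationary in $[\delta]^{\le\omega}$. If $\beta<\delta$, then every member of $\mathcal S_\beta$ is old at $\delta$, so $\mathcal S_\beta\cap\mathcal S_\delta=\emptyset$. Hence $S^2_1\setminus R$ carries a disjoint stationary sequence, which gives one implication.

Conversely, let $\langle\mathcal S_\delta\mid\delta\in A\cap C\rangle$ be a disjoint stationary sequence. For $\delta\in A\cap C\cap R$ we can choose $\beta_\delta<\delta$ and $j_\delta<\omega_1$ with $f_{\beta_\delta}[j_\delta]\in\mathcal S_\delta$. If $A\cap R$ were stationary, Fodor's lemma would give two ordinals $\delta$ with the same pair $(\beta_\delta,j_\delta)$, contradicting disjointness.
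\end{proof}

\subsection{Filtrations}

Let $\chi$ be a sufficiently large regular cardinal and $<_\chi$ a well-ordering of $H(\chi)$. A \emph{filtration} is a continuous increasing sequence $\vec M=\langle M_\alpha\mid\alpha<\omega_2\rangle$ of elementary submodels of $(H(\chi),\in,<_\chi)$ of size $\aleph_1$, such that $\omega_1\subseteq M_0$ and $\langle M_\beta\mid\beta\le\alpha\rangle\in M_{\alpha+1}$ for all $\alpha$. Its union $M$ has size $\aleph_2$ and includes $\omega_2$.

\begin{lemma}\label{enum}
There is a surjection $e:\omega_2\to M$ such that $e\rest\xi\in M_{\xi+1}$ for all $\xi<\omega_2$, and $e[\delta]=M_\delta$ whenever $M_\delta\cap\omega_2=\delta$.
\end{lemma}

\begin{proof}
Let $e(\omega_1\cdot\alpha+i)=e_\alpha(i)$ for $i<\omega_1$, where $e_\alpha$ is the $<_\chi$-least surjection from $\omega_1$ onto $M_\alpha$. Then $e\rest\xi$ is definable from $\langle M_\beta\mid\beta\le\xi\rangle$. If $M_\delta\cap\omega_2=\delta$, then $\delta$ is a limit ordinal and $\omega_1\cdot\delta=\delta$, so $e[\delta]=M_\delta$.
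\end{proof}

\subsection{Cohen reals and square sequences}

The first fact follows from the countable chain condition and the product lemma.

\begin{fact}\label{cohen}
Let $c$ be $\Add(\omega,\omega_1)$-generic over $V$.
\begin{enumerate}
\item[(i)] Every set in $V[c]$ which is coded by a countable set of ordinals belongs to $V[c\rest\alpha]$ for some $\alpha<\omega_1$.
\item[(ii)] For every $\beta<\omega_1$ there is $d\in\omega^\omega\cap V[c]$ which is generic for $\omega^{<\omega}$ over $V[c\rest\beta]$.
\end{enumerate}
\end{fact}

Let $\gamma<\omega_2$. A \emph{square sequence up to $\gamma$} is a sequence $\langle s_\alpha\mid\alpha\le\gamma\text{ limit}\rangle$ such that $s_\alpha$ is club in $\alpha$ of order type at most $\omega_1$, and $s_\beta=s_\alpha\cap\beta$ for every limit point $\beta<\alpha$ of $s_\alpha$. The principle $\square_{\omega_1}$ asserts that such a sequence exists on all limit ordinals below $\omega_2$.

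\begin{fact}\label{extend}
If $\gamma<\xi<\omega_2$, then every square sequence up to $\gamma$ extends to a square sequence up to $\xi$.
\end{fact}

\begin{proof}
We show by induction on $\xi$, for all $\gamma<\xi$, that the interval $(\gamma,\xi]$ carries a coherent sequence with $s_\alpha\subseteq(\gamma,\alpha)$. The successor step is trivial. For limit $\xi$, take a continuous increasing sequence $\langle\xi_i\mid i\le\mathrm{cf}(\xi)\rangle$ from $\gamma$ to $\xi$ in which each $\xi_{i+1}$ is a successor ordinal. Apply the induction hypothesis to the intervals $(\xi_i,\xi_{i+1}]$, and put $s_{\xi_i}=\{\xi_j\mid 0<j<i\}$ for limit $i$.
\end{proof}

\section{Main theorem}\label{secmain}

\begin{theorem}\label{main}
For every $S\subseteq\omega_2$ the following are equivalent:
\begin{enumerate}
\item[(i)] Some stationary set preserving forcing which preserves $\omega_2$ adds a club subset of $\omega_2$ contained in $S$.
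\item[(ii)] There is no club $C\subseteq\omega_2$ such that $S^*\cap C$ carries a disjoint stationary sequence.
\item[(iii)] There is a stationary set preserving forcing of size $\aleph_2$ which preserves all cofinalities and the continuum function, adds a club subset of $\omega_2$ contained in $S$, and forces $\square_{\omega_1}$.
\end{enumerate}
\end{theorem}

Clearly (iii) implies (i). By Lemma \ref{dss}, condition (ii) says that $S^*\cap R$ is stationary. We first derive this from (i), and then show in a series of lemmas that it implies (iii).

\subsection{The condition is necessary}

The argument in this direction follows \cite{FK,Kr09}.

\begin{lemma}\label{necessary}
If (i) holds, then $S^*\cap R$ is stationary.
\end{lemma}

\begin{proof}
Let $C_0\in V$ be a club in $\omega_2$, and let $V'$ be an extension as in (i), with a club $C\subseteq S\cap C_0$. In $V'$ take a continuous $\in$-chain $\langle Y_i\mid i<\omega_1\rangle$ of countable elementary submodels of $H(\chi)$ with $\vec f,C\in Y_0$. Let $Y$ be its union and $\delta=Y\cap\omega_2$. Then $\delta\in C$, and $\delta$ has cofinality $\omega_1$ in $V'$, hence also in $V$.

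For club many $i$ we have $f_\delta[i]=Y_i\cap\omega_2$. This set belongs to $Y$, so by elementarity it equals $f_\beta[i]$ for some $\beta<\delta$. Moreover its supremum lies in $C$. Therefore
\[
E=\{i<\omega_1\mid f_\delta[i]\text{ is old at }\delta\text{ and }\sup f_\delta[i]\in S\}
\]
contains a club in $V'$. Since $E\in V$ and stationary subsets of $\omega_1$ are preserved, $E$ contains a club in $V$. The image of this club under $i\mapsto\sup f_\delta[i]$ is a club in $\delta$ contained in $S$. Thus $\delta\in S^*\cap R\cap C_0$.
\end{proof}

\subsection{The forcing $\A$}

From now on assume that $T_0=S^*\cap R$ is stationary. Let $c$ be $\Add(\omega,\omega_1)$-generic, and work in $V_1=V[c]$. The set $T_0$ is still stationary, and its elements keep their defining properties. For $\alpha<\omega_1$ let $H_\alpha$ be the $H(\omega_2)$ of $V[c\rest\alpha]$.

Fix a filtration $\vec M$ with union $M$ such that $S$, $T_0$, $\vec f$ and $\langle H_\alpha\mid\alpha<\omega_1\rangle$ belong to $M_0$. Let $e$ be as in Lemma \ref{enum}, and write $M_{\omega_2}=M$. The set
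\[
T=\{\delta\in T_0\mid M_\delta\cap\omega_2=\delta\}
\]
is stationary. Let $\Q$ be the set of countable closed subsets of $\omega_2$ contained in $S$, ordered by end-extension.

\begin{definition}
A condition in $\A$ is a function $p\in M$ from a countable subset of $T$ into $\Q$ such that
\[
p\rest\delta\in M_\delta\quad\text{and}\quad p(\delta)\in M_\delta\qquad\text{for every }\delta\in\dom(p).
\]
We let $p'\le p$ if $\dom(p')\supseteq\dom(p)$ and $p'(\delta)$ end-extends $p(\delta)$ for every $\delta\in\dom(p)$.
\end{definition}

Note that $|\A|\le\aleph_2$. For $\delta\in T\cup\{\omega_2\}$ put
\[
\B_\delta=(\A\cap M_\delta)\times(\Q\cap M_\delta).
\]
For $p\in\A$ and $\delta\in\dom(p)$, put $\pi_\delta(p)=(p\rest\delta,p(\delta))\in\B_\delta$.

\begin{lemma}\label{factor}
Let $\delta\in T$ and $(r,q)\in\B_\delta$.
\begin{enumerate}
\item[(i)] $r\cup\{(\delta,q)\}\in\A$.
\item[(ii)] Suppose that $p\in\A$, $\delta\in\dom(p)$ and $(r,q)\le\pi_\delta(p)$. Then
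\[
p'=r\cup\{(\delta,q)\}\cup p\rest(\delta,\omega_2)
\]
is a condition below $p$ and $r$, and $\pi_\delta(p')=(r,q)$. If $p\in M_\eta$, then $p'\in M_\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $r\in M_\delta$ is countable, its domain is contained in $\delta$. This gives (i). In (ii), if $\varepsilon>\delta$ is in $\dom(p)$, then $p'\rest\varepsilon$ is definable from $p\rest\varepsilon$, $\delta$, $r$ and $q$, all of which belong to $M_\varepsilon$. If $p\in M_\eta$, then $\delta\in M_\eta$, so $\delta\le\eta$ and the same reasoning applies to $p'$.
\end{proof}

Let $\theta>\chi$ be a large regular cardinal. Call an elementary submodel of $H(\theta)$ \emph{suitable} if it contains $S,T,\vec f,\vec M,e$ and $\A$ as elements.

\begin{lemma}\label{trace}
\begin{enumerate}
\item[(i)] If $X$ is countable and suitable and $\delta\in X\cap T$, then $X\cap M_\delta\in M_\delta$ and $\sup(X\cap\delta)\in S$.
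\item[(ii)] If $E\subseteq\omega_1$ is stationary and $z\in H(\theta)$, then there is a countable suitable $X$ with $z\in X$, $X\cap\omega_1\in E$ and $X\cap M\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $i=X\cap\omega_1$, so that $X\cap\delta=f_\delta[i]$. Since $i$ lies in every club of $\omega_1$ which belongs to $X$, the set $X\cap\delta$ is old at $\delta$. Hence it belongs to $M_\delta$. It is bounded by some $\xi<\delta$, so
\[
X\cap M_\delta=(e\rest\xi)[X\cap\delta]\in M_\delta .
\]
Finally, $X$ contains a club of $\delta$ included in $S$, and $\sup(X\cap\delta)$ is a limit point of it.

(ii). Take a continuous $\in$-chain $\langle X_i\mid i<\omega_1\rangle$ of countable suitable models containing $z$, and let $\delta=\bigcup_iX_i\cap\omega_2$. Choose $i\in E$ with $X_i\cap\omega_1=i$ and $X_i\cap\omega_2=f_\delta[i]$. Then $X_i\cap M=(e\rest\delta)[f_\delta[i]]\in M$.
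\end{proof}

\subsection{Countably many dense sets}

Fix a countable suitable $X$ with $X\cap M\in M$. For $\delta\in(X\cap T)\cup\{\omega_2\}$ let $\B^X_\delta=\B_\delta\cap X$. For $b=(r,q)\in\B^X_\delta$, we write $\dom(b)$ for $\dom(r)$ and $\pi_\varepsilon(b)$ for $\pi_\varepsilon(r)$. Note that $\dom(b)\subseteq X$. Lemma \ref{factor}(ii) gives:
\begin{equation}\label{proj}
\begin{gathered}
\text{if $\varepsilon\in\dom(b)$, $a\in\B^X_\varepsilon$ and $a\le\pi_\varepsilon(b)$,}\\
\text{then $\pi_\varepsilon(b')=a$ for some $b'\le b$ in $\B^X_\delta$.}
\end{gathered}
\end{equation}
To treat the start of the construction uniformly, we let $\B^X_0$ be a one-element poset, let $\pi_0$ be the constant map onto it, and allow $\varepsilon=0$ whenever we speak of $\varepsilon\in\dom(b)$ in \eqref{proj} or in the definition of a state below.

By Fact \ref{cohen}(i), fix $\alpha<\omega_1$ such that $H_\alpha$ contains the sequence of the posets $\B^X_\delta$, as well as $D\cap X$ for every $D\subseteq\A$ in $X$. A filter on $\B^X_\delta$ is \emph{generic} if it meets all dense subsets which belong to $H_\alpha$.

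The \emph{limit} of a filter $g$ on $\B^X_\delta$ is the pair $\ell(g)=(p,q)$ defined as follows. The domain of $p$ is the union of the domains of the first coordinates $r$ of members of $g$. The value $p(\varepsilon)$ is the closure of the union of the sets $r(\varepsilon)$, and $q$ is the closure of the union of the second coordinates. We say that $g$ is \emph{good} if it is generic and
\[
(p\rest\varepsilon,p(\varepsilon))\in M_\varepsilon\qquad\text{for every }\varepsilon\in\dom(p).
\]
A filter $g$ on $\B^X_\delta$ \emph{lies over} a filter $h$ on $\B^X_\varepsilon$ if $\pi_\varepsilon(b)\in h$ whenever $b\in g$ and $\varepsilon\in\dom(b)$.

A \emph{$\delta$-state} is a triple $(b,\varepsilon,h)$ such that $b\in\B^X_\delta$, $\varepsilon\in\dom(b)$, and $h\in M_\varepsilon$ is a good filter on $\B^X_\varepsilon$ containing $\pi_\varepsilon(b)$. For $\varepsilon=0$ we take $h$ to be the trivial filter, with no further requirement.

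\begin{lemma}\label{good}
Let $\delta\in(X\cap T)\cup\{\omega_2\}$. For every $\delta$-state $(b,\varepsilon,h)$ there is a good filter $g\in M_\delta$ on $\B^X_\delta$ which contains $b$ and lies over $h$.
\end{lemma}

\begin{proof}
We argue by induction on $\delta$. We first construct such a filter in $V_1$, and then use elementarity to find one in $M_\delta$.

\emph{A tree of states.} We assign countably many successors to each $\delta$-state $(b,\varepsilon,h)$. Let $b'\le b$ be any element of $\B^X_\delta$ with $\pi_\varepsilon(b')\in h$. Then $(b',\varepsilon,h)$ is a successor. In addition, for each $\varepsilon'\in\dom(b')$ above $\varepsilon$, the triple $(\pi_{\varepsilon'}(b'),\varepsilon,h)$ is an $\varepsilon'$-state. By the induction hypothesis we can choose a good filter $h'\in M_{\varepsilon'}$ on $\B^X_{\varepsilon'}$ which contains $\pi_{\varepsilon'}(b')$ and lies over $h$. We make $(b',\varepsilon',h')$ a successor as well.

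Now label each $t\in\omega^{<\omega}$ with a state. The root gets the given state, and the immediate extensions of $t$ list all successors of the label of $t$. By Fact \ref{cohen}(i), the labelling belongs to $V[c\rest\beta]$ for some $\beta\ge\alpha$. Let $d$ be generic for $\omega^{<\omega}$ over $V[c\rest\beta]$. Let $(b_n,\varepsilon_n,h_n)$ be the label of $d\rest n$, and let $g$ be the filter generated by the decreasing sequence $\langle b_n\mid n<\omega\rangle$.

Each $h_{n+1}$ equals or lies over $h_n$, so
\begin{equation}\label{over}
\pi_{\varepsilon_n}(b_m)\in h_n\qquad\text{whenever }n\le m.
\end{equation}
In particular $g$ lies over every $h_n$.

\emph{The filter $g$ is generic.} Let $D\in H_\alpha$ be dense in $\B^X_\delta$, and let $(b,\varepsilon,h)$ be any state. By \eqref{proj}, the set
\[
\{\pi_\varepsilon(b')\mid b'\le b,\ b'\in D\}
\]
is dense below $\pi_\varepsilon(b)$. It belongs to $H_\alpha$, so $h$ meets it. Hence the state has a successor whose first component is in $D$. The nodes with such labels therefore form a dense subset of $\omega^{<\omega}$ in $V[c\rest\beta]$, and $b_n\in D$ for some $n$.

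\emph{The filter $g$ is good.} Let $\ell(g)=(p,q)$, and consider $n$ with $\varepsilon_n>0$. We claim that
\begin{equation}\label{limit}
(p\rest\varepsilon_n,p(\varepsilon_n))=\ell(h_n).
\end{equation}
Let $a\in h_n$. By \eqref{proj}, the conditions $b'$ such that $\pi_{\varepsilon_n}(b')$ either extends $a$ or is incompatible with $a$ are dense below $b_n$. So some $b_m$ with $m\ge n$ is of this kind, and \eqref{over} shows that $\pi_{\varepsilon_n}(b_m)\le a$. Thus the conditions $\pi_{\varepsilon_n}(b_m)$ generate $h_n$, which proves \eqref{limit}.

Now let $\varepsilon\in\dom(p)$, say $\varepsilon\in\dom(b_k)$. Every label above $d\rest k$ has a successor whose second component is at least $\varepsilon$. By the genericity of $d$, there is $n$ with $\varepsilon_n\ge\varepsilon$. If $\varepsilon_n=\varepsilon$, then $(p\rest\varepsilon,p(\varepsilon))\in M_\varepsilon$ by \eqref{limit}, because $h_n\in M_\varepsilon$. If $\varepsilon_n>\varepsilon$, the same conclusion follows from \eqref{limit} and the goodness of $h_n$.

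\emph{Reflection into $M_\delta$.} Let $\gamma=\sup(X\cap\delta)<\delta$. We have $X\cap M_\delta\in M_\delta$, by Lemma \ref{trace}(i) if $\delta<\omega_2$ and by the choice of $X$ otherwise. The poset $\B^X_\delta$ is definable from $X\cap M_\delta$, $S$, $T_0$ and $\langle M_\eta\mid\eta\le\gamma\rangle$, so it belongs to $M_\delta$. Goodness of a filter on this poset is definable from the same parameters and $H_\alpha$. The components $b,\varepsilon,h$ of the given state also belong to $M_\delta$. We have shown that a good filter containing $b$ and lying over $h$ exists in $H(\chi)$. By elementarity there is one in $M_\delta$.
\end{proof}

\begin{lemma}\label{countable}
The forcing $\A$ adds no countable sequences of ordinals and is stationary set preserving.
\end{lemma}

\begin{proof}
Let $X$ be as above and $p_0\in\A\cap X$. By Lemma \ref{good} with $\delta=\omega_2$ and $\varepsilon=0$, there is a good filter $g\in M$ on $\B^X_{\omega_2}$ containing $(p_0,\emptyset)$. Let $\ell(g)=(p,q)$. Then $p\in M$.

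For $\varepsilon\in\dom(p)$, genericity implies that $p(\varepsilon)$ is a union of an end-extending chain in $\Q$ which is cofinal in $X\cap\varepsilon$, together with the point $\sup(X\cap\varepsilon)$. This point is in $S$ by Lemma \ref{trace}(i), so $p(\varepsilon)\in\Q$. Since $g$ is good, $p\in\A$.

If $D\in X$ is dense in $\A$, then $(D\cap X)\times(\Q\cap M\cap X)$ is a dense subset of $\B^X_{\omega_2}$ in $H_\alpha$. So $p$ extends $p_0$ and an element of $D\cap X$ for every such $D$. It follows that $p$ decides every name in $X$ for a countable sequence of ordinals, and forces $X\cap\omega_1$ into every club of $\omega_1$ with a name in $X$. The lemma now follows from Lemma \ref{trace}(ii).
\end{proof}

\subsection{The generic ladders}

Let $G$ be $\A$-generic over $V_1$ and $V_2=V_1[G]$. Put $T_G=\bigcup_{p\in G}\dom(p)$. For $\delta\in T_G$ let
\[
C_\delta=\bigcup\{p(\delta)\mid p\in G,\ \delta\in\dom(p)\}.
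\]
By density, $C_\delta$ is a club in $\delta$ contained in $S$. Its proper initial segments are countable and $\delta$ still has cofinality $\omega_1$, so its order type is $\omega_1$.

\begin{lemma}\label{ladders}
\begin{enumerate}
\item[(i)] The forcing $\A$ preserves $\omega_2$ and the value of $2^{\aleph_1}$.
\item[(ii)] In $V_2$, let $q_0\in\Q\cap M$, and let $D_i$ for $i<\omega_1$ be subsets of $\Q\cap M$ which are dense below $q_0$. Then there is $\delta\in T_G$ such that $C_\delta$ end-extends $q_0$ and has an initial segment in every $D_i$.
\end{enumerate}
Here $\Q$ and $M$ keep their meaning from $V_1$.
\end{lemma}

\begin{proof}
Work in $V_1$. Let $p_0\in\A$ and $q_0\in\Q\cap M$. Since $T$ is stationary, we can find a suitable $K$ with $K\cap\omega_2=\delta\in T$ which contains $p_0$, $q_0$ and any given names. Then $K\cap M=e[\delta]=M_\delta$, so $\B_{\omega_2}\cap K=\B_\delta$. Let $p_1=p_0\cup\{(\delta,q_0)\}$, which is a condition by Lemma \ref{factor}(i).

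Suppose that $E\in K$ is dense below $(p_0,q_0)$ in $\B_{\omega_2}$. For any $p\le p_1$, elementarity gives $(r,q)\in E\cap K$ below $\pi_\delta(p)$. By Lemma \ref{factor}(ii), some $p'\le p$ extends $r$ and has $p'(\delta)=q$. Therefore $p_1$ forces:
\begin{equation}\label{meet}
\text{there is $(r,q)\in E\cap K$ with $r\in\dot G$ and $q$ an initial segment of $\dot C_\delta$.}
\end{equation}

(i). Let $\dot u\in K$ be a name for a function from $\omega_1$ into $\omega_2$. For each $i<\omega_1$, apply \eqref{meet} to the set of pairs $(r,q)$ such that $r$ decides $\dot u(i)$. We see that $p_1$ forces $\dot u$ to be bounded by $\delta$ and to belong to $V_1[\dot G\cap M_\delta]$, where it is determined by a name of size $\aleph_1$ over $\A\cap M_\delta$. Hence $\omega_2$ is preserved. There are only $2^{\aleph_1}$ such names, so the value of $2^{\aleph_1}$ is preserved too.

(ii). Suppose that $p_0$ forces the hypothesis and $\langle\dot D_i\mid i<\omega_1\rangle\in K$. Apply \eqref{meet} to the sets $\{(r,q)\mid r\Vdash q\in\dot D_i\}$. Then $p_1\le p_0$ forces that $\delta$ is as required.
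\end{proof}

\subsection{The club and the square sequence}

Work in $V_2$. Let $\PP$ consist of the pairs $r=(a,\vec s)$ such that $a\subseteq S$ is a nonempty closed bounded subset of $\omega_2$ and $\vec s$ is a square sequence up to $\max a$. We call $\max a$ the \emph{height} of $r$. The ordering is end-extension in both coordinates. By Fact \ref{extend}, every condition has an extension of any larger height in $S$.

Fix a filtration $\vec N$ with union $N$ such that $S$, $\PP$, $\Q\cap M$ and $\langle C_\delta\mid\delta\in T_G\rangle$ belong to $N_0$. Then $\Q\cap M\subseteq N$, and every $C_\delta$ is in $N$. Define
\[
\R=\PP\cap N .
\]

\begin{lemma}\label{distr}
The forcing $\R$ adds no $\omega_1$-sequences of ordinals.
\end{lemma}

\begin{proof}
Let $e':\omega_2\to N$ be given by Lemma \ref{enum}. For $\xi\in S$ put $u(\xi)=e'(\eta)$, where $(\eta,\zeta)$ is the pair coded by the order type of $S\cap\xi$ under G\"odel pairing. Then $u\rest\xi\in N$ for every $\xi<\omega_2$, and $u$ takes each value in $N$ on an unbounded set.

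Fix $r\in\R$ and $\xi_0\in S$ above the height of $r$. Let $x\subseteq S$ be a closed bounded set of order type at most $\omega_1+1$ with $\min x=\xi_0$. By recursion on $\xi\in x$, we define a decreasing sequence of conditions $r_\xi\le r$ in $\PP$, where $r_\xi$ has height $\xi$.
\begin{itemize}
\item Suppose that $\xi$ is not a limit point of $x$. Let $r^-$ be the preceding condition, with $r^-=r$ if $\xi=\xi_0$. If $u(\xi)$ is an extension of $r^-$ in $\PP$ of height less than $\xi$, put $r'=u(\xi)$. Otherwise put $r'=r^-$. Let $r_\xi$ be the $<_\chi$-least extension of $r'$ of height $\xi$.
\item Suppose that $\xi$ is a limit point of $x$. Take the union of the earlier conditions, add $\xi$ to the first coordinate, and put $s_\xi=x\cap\xi$. This is a condition, since $\xi\in S$ and the same rule was used at all smaller limit points of $x$.
\end{itemize}
Let $\Phi(x)=r_{\max x}$. If $y$ end-extends $x$, then $\Phi(y)\le\Phi(x)$. Moreover $\Phi(x)$ is definable from $x$, $r$, $\PP$ and $u\rest(\max x+1)$. Hence $\Phi(x)\in\R$ whenever $x\in N$.

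Let $O_i$ for $i<\omega_1$ be open dense subsets of $\R$, and put
\[
D_i=\{q\in\Q\cap M\mid\min q=\xi_0\text{ and }\Phi(q)\in O_i\}.
\]
We check that $D_i$ is dense below $\{\xi_0\}$. Given $q\in\Q\cap M$ with minimum $\xi_0$, choose $r'\le\Phi(q)$ in $O_i$. Then choose $\xi\in S$ above the height of $r'$ with $u(\xi)=r'$. We have $q\cup\{\xi\}\in\Q\cap M$ and $\Phi(q\cup\{\xi\})\le r'$, so $q\cup\{\xi\}\in D_i$.

By Lemma \ref{ladders}(ii), there is $\delta\in T_G$ such that $C_\delta$ has minimum $\xi_0$ and has an initial segment in every $D_i$. The set $x=C_\delta\cup\{\delta\}$ is closed, has order type $\omega_1+1$, is contained in $S$, and belongs to $N$. Thus $\Phi(x)$ is an extension of $r$ in $\bigcap_{i<\omega_1}O_i$.
\end{proof}

We can now finish the proof of the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{dss} and \ref{necessary}, it remains to prove (iii) under the assumption that $S^*\cap R$ is stationary. Consider the iteration
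\[
\Add(\omega,\omega_1)*\dot\A*\dot\R .
\]
Each factor has size at most $\aleph_2$, so the iteration has a dense subset of size $\aleph_2$. By Lemmas \ref{countable}, \ref{ladders} and \ref{distr}, it preserves $\omega_1$, $\omega_2$ and the stationary subsets of $\omega_1$. By its size, it preserves all larger regular cardinals. Hence it preserves all cofinalities.

Adding $\aleph_1$ Cohen reals does not change the continuum function. The other two factors add no reals and do not change $2^{\aleph_1}$, by the same three lemmas. Since they have size at most $\aleph_2$, they do not change $2^\kappa$ for $\kappa\ge\aleph_2$ either.

Finally, by the elementarity of $N$, every condition in $\R$ has extensions in $\R$ of arbitrarily large height. So a generic filter for $\R$ yields a club subset of $\omega_2$ contained in $S$, and a $\square_{\omega_1}$-sequence.
\end{proof}

\subsection{Consequences}

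\begin{cor}\label{square}
In ZFC, there is a forcing of size $\aleph_2$ which forces $\square_{\omega_1}$ and preserves all cofinalities, the continuum function and the stationary subsets of $\omega_1$.
\end{cor}

\begin{proof}
For $S=\omega_2$, the trivial forcing witnesses (i) of Theorem \ref{main}.
\end{proof}

By Jensen's theorem, $\square_{\omega_1}$ yields a special $\omega_2$-Aronszajn tree. So however large $2^{\aleph_0}$ and $2^{\aleph_1}$ are, the tree property at $\omega_2$ can always be destroyed without changing cofinalities or the continuum function.

\begin{cor}
The following are equivalent:
\begin{enumerate}
\item[(i)] Every fat subset of $\omega_2$ acquires a club in some stationary set preserving extension which preserves all cardinals.
\item[(ii)] No stationary subset of $S^2_1$ carries a disjoint stationary sequence.
\end{enumerate}
\end{cor}

\begin{proof}
If (ii) holds and $S$ is fat, then $S^*\cap C$ is stationary for every club $C$, and Theorem \ref{main} applies. Conversely, suppose that a stationary set $A\subseteq S^2_1$ carries a disjoint stationary sequence. Let $S$ be the union of $A$ and the set of ordinals below $\omega_2$ of cofinality $\omega$. Then $S^*=A$, so $S$ is fat, and condition (ii) of Theorem \ref{main} fails.
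\end{proof}

\section{Open questions}

\begin{que}
Can $\square_{\omega_n}$ be forced over every model of ZFC without collapsing cardinals, for $2\le n<\omega$?
\end{que}

Our argument does not answer this, even for $n=2$. The construction in Lemma \ref{good} has length $\omega$, so at each step only finitely many filters have been fixed. For a model of size $\aleph_1$, one would have to continue after infinitely many filters have been fixed, and their union need not be generic.

\begin{que}
Can the forcing in Corollary \ref{square} be chosen to be proper?
\end{que}

We obtain generic conditions only for those countable $X$ with $X\cap M\in M$. There are enough of these to preserve stationary subsets of $\omega_1$, but they need not contain a club.

\begin{thebibliography}{99}
\bibitem{Ab} U. Abraham, On forcing without the continuum hypothesis, \emph{J. Symbolic Logic} 48 (1983), 658--661.
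\bibitem{AS} U. Abraham and S. Shelah, Forcing closed unbounded sets, \emph{J. Symbolic Logic} 48 (1983), 643--657.
\bibitem{As} D. Asper\'o, A forcing notion collapsing $\aleph_3$ and preserving all other cardinals, \emph{J. Symbolic Logic} 83 (2018), 1579--1594.
\bibitem{BHK} J. Baumgartner, L. Harrington and E. Kleinberg, Adding a closed unbounded set, \emph{J. Symbolic Logic} 41 (1976), 481--482.
\bibitem{DD} G. Dolinar and M. D\v zamonja, Forcing $\square_{\omega_1}$ with finite conditions, \emph{Ann. Pure Appl. Logic} 164 (2013), 49--64.
\bibitem{Fr} S.-D. Friedman, Forcing with finite conditions, in \emph{Set Theory: Centre de Recerca Matem\`atica, Barcelona, 2003--2004}, Birkh\"auser, 2006, 285--295.
\bibitem{FK} S.-D. Friedman and J. Krueger, Thin stationary sets and disjoint club sequences, \emph{Trans. Amer. Math. Soc.} 359 (2007), 2407--2420.
\bibitem{Kr09} J. Krueger, Some applications of mixed support iterations, \emph{Ann. Pure Appl. Logic} 158 (2009), 40--57.
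\bibitem{Kr14} J. Krueger, Coherent adequate sets and forcing square, \emph{Fund. Math.} 224 (2014), 279--300.
\bibitem{Mi} W. Mitchell, $I[\omega_2]$ can be the nonstationary ideal on $\mathrm{Cof}(\omega_1)$, \emph{Trans. Amer. Math. Soc.} 361 (2009), 561--601.
\bibitem{Ne14} I. Neeman, Forcing with sequences of models of two types, \emph{Notre Dame J. Formal Logic} 55 (2014), 265--298.
\bibitem{Ne17} I. Neeman, Two applications of finite side conditions at $\omega_2$, \emph{Arch. Math. Logic} 56 (2017), 983--1036.
\bibitem{St} M. C. Stanley, Forcing closed unbounded subsets of $\omega_2$, \emph{Ann. Pure Appl. Logic} 110 (2001), 23--87.
\end{thebibliography}

\end{document}
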